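\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\T}{\mathcal T}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\dv}{\operatorname{div}_\gamma}

\begin{document}

\title{Ancient flows of entropy close to $\sqrt2$ and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that there is a constant $\eps_0>0$, independent of the dimension, such that every possibly singular self-shrinking hypersurface of entropy at most $\sqrt2+\eps_0$ is a quadric: a hyperplane, a round cylinder, or a minimal quadratic cone times a Euclidean space. In particular, a closed minimal hypersurface of $S^{m+1}$ of volume at most $(\sqrt2+\eps_0)|S^m|$ is an equator or a Clifford hypersurface. The key step is a pointwise gradient estimate for all ancient flows in this entropy range. It also implies that mean curvature flow is unique in this range, including through singularities modelled on minimal cones.
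\end{abstract}

\maketitle

\section{Introduction}

Hypersurfaces $M_t\subset\R^{n+1}$ move by mean curvature flow if $\partial_tx=\mathbf H$. By Huisken's monotonicity formula \cite{Hu90}, singularities are modelled on \emph{shrinkers}, i.e.\ possibly singular solutions of $\mathbf H+x^\perp/2=0$. The shrinkers that can occur are constrained by the Colding--Minicozzi entropy \cite{CM},
\[
\Ent[M]=\sup_{x,r}F_{x,r}[M],\qquad F_{x,r}[M]=\int_M(4\pi r)^{-n/2}e^{-|y-x|^2/4r},
\]
which does not increase along the flow. This leads to two basic questions. Which singularities can a flow of small entropy form? And is its evolution through them unique?

In $\R^3$ the answers are due to Bernstein--Wang \cite{BW2} and Choi--Haslhofer--Hershkovits \cite{CHH}. In higher dimensions, Choi--Haslhofer--Hershkovits--White \cite{CHHW} proved uniqueness through neck singularities, but had to work around the absence of a list of low entropy shrinkers. As they point out, such a list would have to include a classification of the minimal hypersurfaces of small area in spheres. In this paper we answer both questions in a range of entropies that does not depend on the dimension.

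\subsection{Classification of low entropy shrinkers}

\begin{definition}[quadric]
A shrinker is a \emph{quadric} if it has multiplicity one and, up to rotation, is
\begin{enumerate}
\item a hyperplane,
\item a \emph{cylinder} $S^k(\sqrt{2k})\times\R^{n-k}$, where $1\le k\le n$, or
\item a cone $C_{p,q}\times\R^{n-p-q-1}$, where $p,q\ge1$ and
\[
C_{p,q}=\{q|x|^2=p|y|^2\}\subset\R^{p+1}\times\R^{q+1}.
\]
\end{enumerate}
\end{definition}

Their entropies are $1$, $\lambda_k=|S^k|(k/2\pi e)^{k/2}$, and $\lambda_p\lambda_q/\lambda_{p+q}$, respectively. The numbers $\lambda_k$ decrease to $\sqrt2$, see \cite{St}.

\begin{theorem}[classification of low entropy shrinkers]\label{main}
There exists $\eps_0>0$ such that, for every $n$, every possibly singular shrinker in $\R^{n+1}$ with entropy at most $\sqrt2+\eps_0$ is a quadric.
\end{theorem}

Nothing is assumed about topology, convexity, symmetry or stability. Since $\eps_0$ is independent of $n$, the range contains all quadrics with $k,p,q$ above a fixed number. These are about $n^2/4$ shrinkers, most of them singular. Applying the theorem to cones gives:

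\begin{corollary}[minimal hypersurfaces of small volume]\label{sphere}
A closed minimal hypersurface immersed in $S^{m+1}$ with volume at most $(\sqrt2+\eps_0)|S^m|$ is an equator or a Clifford hypersurface.
\end{corollary}

\subsection{Ancient flows and uniqueness}

Theorem \ref{main} rests on an estimate for arbitrary ancient flows. Let $|A|$ be the usual norm of the second fundamental form and $\|A\|$ its operator norm. A \emph{boundary flow} is a unit-regular integral Brakke flow that bounds a domain, see Section \ref{prelim}.

\begin{theorem}[gradient estimate]\label{grad}
For every $\delta>0$ there exists $\eps>0$, independent of the dimension, with the following property. If an ancient boundary flow has entropy at most $\sqrt2+\eps$ and is not a static hyperplane, then at every regular point
\[
A\ne0,\qquad \|A\|\le\delta|A|,\qquad|\nabla A|\le\delta|A|^2.
\]
\end{theorem}

The uniqueness theorems of \cite{CHH,CHHW} and Bamler--Lai \cite{BL} concern cylindrical singularities. They produce mean-convex neighborhoods and then apply \cite{HW2}. This route is not available at minimal cones, which do occur as tangent flows \cite{Ve}. Theorem \ref{grad} provides a substitute.

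\begin{theorem}[uniqueness]\label{unique}
If $M\subset\R^{n+1}$ is a closed embedded hypersurface with $\Ent[M]<\sqrt2+\eps_0$, then its level set flow does not fatten. More precisely, for small $h>0$ the level set flow of the $h$-neighborhood of $M$ has space-time volume at most $C(M)h$.
\end{theorem}

\subsection{Relationship with prior classification results}

The round sphere minimizes entropy among closed shrinkers \cite{CIMW} and closed hypersurfaces \cite{BW1,Z1}. Stronger bounds under topological hypotheses are due to Ilmanen--White \cite{IW}, Bernstein--Wang \cite{BW3} and Hershkovits--White \cite{HW1}. The Solomon--Yau conjecture states that the \emph{least} volume of a non-equatorial minimal hypersurface of a sphere is attained by a Clifford hypersurface. It was proved by Marques--Neves \cite{MN} in $S^3$, and in general in the recent preprint \cite{OAI}, which we do not use. For large $m$, Corollary \ref{sphere} determines the lowest $m/2-O(1)$ volumes, and shows that all non-Clifford examples have larger volume by a fixed factor.

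For large $n$, Theorem \ref{main} implies that the hyperplane and the sphere are the only shrinkers below the neck $S^{n-1}\times\R$, contrary to the expectation recorded in \cite[Sec.~1.3]{CHHW}. We do not compute $\eps_0$, and in low dimensions our range contains only hyperplanes. In particular, we do not settle the corresponding question for $n=3$.

\subsection{Outline of the proofs}

The guiding picture is that a flow of entropy close to $\sqrt2$ has an almost affine unit normal, $\nu\approx Bx+z$, where $\|B\|$ is small. We measure this by an \emph{excess}.

In Section \ref{descent} we apply Lorentz boosts to the graph of the signed distance function of a non-cylindrical shrinker. This yields a sweepout, one member of which flows to a non-flat shrinker of lower entropy. We claim no novelty for the principle of descending along a sweepout built from a distance function; see \cite{MN,KZ}, and compare \cite{OAI}. The area bound is a version of the area theorem for null hypersurfaces in general relativity.

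In Section \ref{tools} we add a curvature term to Brendle's logarithmic Sobolev inequality \cite{Br}. In the spirit of Perelman's pseudolocality \cite{Pe}, this gives a local regularity theorem with absolute constants.

In Section \ref{fine} we show that a small excess improves itself. The excess is a tilt relative to a calibration, as in \cite{FHLS}. In Section \ref{small} we follow the descending flow backwards, and conclude that all non-flat shrinkers in our range have small excess. In Section \ref{gradsec} we propagate this forwards to any given point of an ancient flow, which proves Theorem \ref{grad}.

In Section \ref{class} we deduce a spectral gap, and from it the classification, using Hersch's trick as in \cite{EI}. Section \ref{app} contains the proof of uniqueness.

\section{Preliminaries and notation}\label{prelim}

Unless stated otherwise, $C$ and $c$ are positive constants that do not depend on the dimension or on the flow.

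\subsection{Gaussian measures}
Let $\gamma_r$ be the probability measure on $\R^{n+1}$ with density proportional to $e^{-|x|^2/4r}$, let $\gamma=\gamma_1$, and let $P_r$ be convolution with $\gamma_r$. Thus $F_{x,r}[\mu]=\sqrt{4\pi r}\,P_r\mu(x)$. We write $F=F_{0,1}$, $\rho=(4\pi)^{-n/2}e^{-|x|^2/4}$, $x_e=x\cdot e$, and $\dv X=\operatorname{div}X-\frac12x\cdot X$. We use the standard inequalities
\begin{gather}
\operatorname{Var}_\gamma h\le2\int|Dh|^2d\gamma,\qquad\int(\dv X)^2d\gamma\le\int\big(\tfrac12|X|^2+|DX|^2\big)d\gamma,\label{G1}\\
P_rh(y)\le\big(P_rh^p(x)\big)^{1/p}\exp\tfrac{|x-y|^2}{4r(p-1)}\qquad(h\ge0,\ p>1),\label{G2}\\
\|P_rh\|_{L^q(\gamma_s)}\le\|h\|_{L^p(\gamma_{s+r})}\qquad\text{if }(q-1)s\le(p-1)(s+r).\label{G3}
\end{gather}
Here \eqref{G2} is H\"older's inequality and \eqref{G3} is Nelson's hypercontractivity \cite{Ne}. Completing the square gives
\begin{equation}\label{G4}
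P_r(\rho\mu)(y)=s^{-1/2}F_{(1-s)y,s}[\mu]\,\gamma_{1+r}(y),\qquad s=\tfrac r{1+r}.
\end{equation}

\subsection{Shrinkers}
A shrinker is a nonzero integral $n$-varifold $\Sigma$ of finite entropy that is stationary for $F$. Its entropy equals $F[\Sigma]$, see \cite{KZ}. Suppose that $F[\Sigma]<3/2$. By \cite[Sec.~3.2, 4.1]{CHHW}, $\Sigma$ has multiplicity one, its singular set has dimension at most $n-4$, its regular part is connected, and it bounds an open set $\Omega$. Unless it is flat, it meets every open halfspace whose boundary contains $0$. The regular part is real analytic. It contains every point at which $\Sigma$ is touched by a ball, since there the tangent cone lies in a halfspace.

Let $\nu$ be the outward normal, $A=D\nu$, $H=\tr A$, $\sigma=\rho\,\mathcal H^n\llcorner\Sigma$, and
\[
\mathcal L=\Delta-\tfrac12x\cdot\nabla,\qquad L=\mathcal L+|A|^2+\tfrac12.
\]
Then $\mathcal Lx=-x/2$, $L\nu=\nu/2$ and $LH=H$. There are cutoff functions $\eta_j\to1$, compactly supported in $\reg\Sigma$, with $\int(1+|x|^2)|\nabla\eta_j|^2d\sigma\to0$. We use two results of Zhu \cite{Z1,Z2} about such shrinkers:
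\begin{enumerate}
\item[(Z1)] If $H$ does not change sign, then $\Sigma$ is a cylinder or a stationary cone.
\item[(Z2)] If $\Sigma$ is a non-flat cone, then on the regular part of its link the infimum of $\int(|\nabla\psi|^2-|A|^2\psi^2)/\int\psi^2$ over compactly supported $\psi$ is at most $-(n-1)$.
\end{enumerate}

\subsection{Flows}
A \emph{boundary flow} is a unit-regular integral Brakke flow $\{\mu_t\}$ of finite entropy, together with a union of components of the complement of its space-time support. We require that this set contains exactly one side of the flow at each regular point, and that its time slices satisfy $|D1_{\Omega_t}|\le\mu_t$. By the local regularity theorem \cite{Wh}, limits of entropy less than $3/2$ are again boundary flows.

We renormalize around the space-time origin. Thus $\tau=-\log|t|$, and $\bar\mu_\tau,\bar\Omega_\tau$ arise from $\mu_t,\Omega_t$ by dilating by $e^{\tau/2}$. We put
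\[
\sigma=\sigma_\tau=\rho\bar\mu_\tau,\qquad F(\tau)=F[\bar\mu_\tau],\qquad S=H-\tfrac12x\cdot\nu,\qquad\Box=|t|(\partial_t-\Delta).
\]
Geometric quantities refer to the renormalized flow unless we say otherwise. The monotonicity formula gives $-dF\ge\big(\int_{\reg}S^2d\sigma\big)d\tau$. For $u$ compactly supported in the regular part,
\begin{equation}\label{mono}
\frac d{d\tau}\int u\,d\sigma=\int(\Box u-S^2u)\,d\sigma.
\end{equation}
With $V=2|A|^2$ we have, in orthonormal frames,
\begin{equation}\label{evol}
\begin{gathered}
\Box x=\tfrac12x,\qquad\Box\nu=|A|^2\nu,\qquad\Box A=(|A|^2-\tfrac12)A,\\
\Box V=V(V-1)-4|\nabla A|^2.
\end{gathered}
\end{equation}
When one differentiates the equation for $A$, the terms containing $H$ or $\nabla H$ cancel. In terms of the principal curvatures $\kappa_i$ one finds
\begin{equation}\label{evol2}
\begin{split}
\Box|\nabla A|^2&=-2|\nabla^2A|^2+2(|A|^2-1)|\nabla A|^2+3\big|\nabla|A|^2\big|^2\\
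&\qquad+6\sum(\kappa_i^2-2\kappa_i\kappa_j)(\nabla_kA_{ij})^2\\
&\le-2|\nabla^2A|^2+C|A|^2|\nabla A|^2.
\end{split}
\end{equation}
Finally, pairing the symmetric tensor $\nabla A$ with the symmetrization of $\nabla|A|\otimes A$ yields
\begin{equation}\label{kato}
\big|\nabla|A|\big|^2\le\tfrac13\big(1+2\|A\|^2/|A|^2\big)|\nabla A|^2.
\end{equation}

\section{Descent from non-cylindrical shrinkers}\label{descent}

In this section, $\Sigma$ is a non-flat shrinker with $F[\Sigma]<3/2$, and
\[
Q(f)=\int\big(|\nabla f|^2-(|A|^2+\tfrac12)f^2\big)d\sigma
\]
is the second variation of $F$.

\begin{lemma}[unstable directions]\label{index}
If $\Sigma$ is not a cylinder, then $Q$ is negative definite on an $(n+3)$-dimensional subspace of $C_c^\infty(\reg\Sigma)$.
\end{lemma}

\begin{proof}
We may use $H$ and the components $\nu_i$ as test functions, because
\[
Q(\eta_ju,\eta_jv)=\int\Big(uv|\nabla\eta_j|^2-\tfrac12\eta_j^2(uLv+vLu)\Big)d\sigma.
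\]
Assume first that $\Sigma$ does not split off a line, so that the $\nu_i$ are linearly independent.

Suppose that $\Sigma$ is not a cone. By (Z1), $H$ changes sign. There is a test function $f$ with
\begin{equation}\label{neg}
Q(f)<-\int f^2d\sigma.
\end{equation}
Otherwise $\eta_jH_+$ would be a null sequence of a nonnegative form. Then $H_+$ would solve $LH_+=H_+$, contradicting the strong maximum principle. The first variation formula for the fields $e$, $|x|^2e$ and $x_ex$ shows that $\int H\nu\,d\sigma=0$. Thus $Q$ is negative definite on the span of $H$ and the $\nu_i$. If $g$ is the $L^2$-projection of $f$ to this span, then $f-g$ is $Q$-orthogonal to it, and $Q(f-g)\le Q(f)+\int g^2d\sigma<0$.

Suppose that $\Sigma$ is a cone, so that $n\ge4$. By (Z2) there is $\psi$ on the link with $\int(|\nabla\psi|^2-|A|^2\psi^2)<-(n-2)\int\psi^2$. The $\nu_i$ lie in the kernel of this form, so we may take $\psi$ orthogonal to them. For radial functions $g(r)$,
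\[
Q(g\psi)\le c(\psi)\int_0^\infty\Big(g'^2-\big(\tfrac{n-2}{r^2}+\tfrac12\big)g^2\Big)r^{n-1}e^{-r^2/4}dr.
\]
If $n=4$, the potential exceeds the Hardy constant and the index is infinite. If $n\ge5$, replace $n-2$ by $n-3$ in the potential. The resulting operator has the eigenfunctions $1/r$ and $r-2(n-2)/r$, with eigenvalues $1$ and $0$. This gives two negative directions that are $Q$-orthogonal to the $\nu_i$, and $f=\psi/r$ satisfies \eqref{neg}.

Finally, each Euclidean factor with coordinate $y$ contributes the additional negative direction $yf$, by \eqref{neg}.
\end{proof}

\subsection{Boosted distance functions}\label{boost}
Given $\psi\in C_c^\infty(\reg\Sigma)$ and a small $\delta\ge0$, let $\Sigma_\delta$ be the normal graph of $\delta\psi$. Let $d$ be its signed distance function, positive outside. For $a=\alpha e$ with $|e|=1$ and $0\le\alpha<1$, put $\Gamma=(1-\alpha^2)^{-1/2}$ and consider the Lorentz boost
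\[
L_a(x^\perp,x_e,t)=\big(x^\perp,\ \Gamma(x_e-\alpha t),\ \Gamma(t-\alpha x_e)\big).
\]
It maps the graph of $d$ to the graph of a $1$-Lipschitz function $u_a:\R^{n+1}\to\R$. For $|a|=1$ we put $u_a(x)=-a\cdot x$. When $\delta=0$, we write $\Omega_{a,b}=\{u_a<b\}$.

The function $u_a$ depends continuously on $(a,\delta)$, locally uniformly, also at $|a|=1$. To see this, let $(y,u)=L_a(x,d(x))$ and $k=\Gamma(1+\alpha)$. Then
\[
u+y_e=(d+x_e)/k,\qquad u-y_e=k(d-x_e).
\]
Let $x^\perp$ be bounded. Since $\Sigma$ meets all open halfspaces through $0$, there is an $R$ such that $d-x_e$ is uniformly negative for $x_e\ge R$ and uniformly positive for $x_e\le-R$. Also, $d+x_e$ is nondecreasing in $x_e$. So as $k\to\infty$, a bound for $y$ forces $|x_e|\le R$, and hence $u+y_e\to0$.

Let $|a|<1$. Apart from the image of the singular set, the graph of $u_a$ is the union of the null \emph{generators} $s\mapsto L_a(p+s\nu,s)$. Here $p\in\reg\Sigma_\delta$, and $s$ ranges over the interval $I_p=\{s:d(p+s\nu)=s\}$. Distinct generators meet only at endpoints, and $|Du_a|=1$ almost everywhere. Put
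\[
j_p(s)=\det(1+sA)\,e^{-s\,p\cdot\nu/2}\,1_{I_p}(s),\qquad s_p(a,b)=\frac{a\cdot p+b/\Gamma}{1-a\cdot\nu}.
\]
The generator of $p$ reaches height $b$ at $s=s_p(a,b)$, say at the point $(y,b)$. Since $L_a$ preserves the Minkowski metric,
\[
|dy|^2=|(1+sA)dp|^2,\qquad|y|^2-b^2=|p|^2+2s\,p\cdot\nu.
\]
So the $\rho$-weighted Jacobian of $p\mapsto y$ is $e^{-b^2/4}j_p(s_p)$, and
\begin{equation}\label{area}
F[\{u_a=b\}]\le e^{-b^2/4}\int_{\Sigma_\delta}j_p(s_p(a,b))\,\rho.
\end{equation}
On $I_p$ we have
\begin{equation}\label{logj}
\partial_s\log j_p=S-s\sum_i\frac{\kappa_i^2}{1+s\kappa_i}.
\end{equation}
In particular, if $\delta=0$, then $j_p$ decreases as $s$ moves away from $0$. In general, for $s'$ between $0$ and $s$,
\begin{equation}\label{unimodal}
j_p(s)\le(1+o(1))\,j_p(s')\qquad\text{uniformly as }\delta\to0.
\end{equation}
Indeed, $S=O(\delta)$ has compact support, so this is clear for bounded $s$. If $p$ lies in that support and $I_p$ contains a very large $|s|$, then $|p\cdot\nu|$ is bounded below by the halfspace property. Hence so is $|H|$, and $j_p$ decreases for large $|s|$ by \eqref{logj}.

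\begin{lemma}[level sets]\label{levels}
If $\Sigma$ is not a cylinder, then $\psi$ can be chosen such that for all small $\delta>0$:
\begin{enumerate}
\item $\sup_{a,b}F[\{u_a=b\}]<F[\Sigma]$ and $F[\{u_a=b\}]\le3e^{-b^2/4}$;
\item $\|F_{\cdot,1/2}[\{u_a=b\}]\|_{L^q(\gamma_{1/2})}\le e^{Cq}$ for $|b|\le5$ and $q\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $|a|<1$.

(1) The second bound follows from \eqref{area} and \eqref{unimodal}. By Lemma \ref{index} (unstable directions), we can choose $\psi$ with $Q(\psi)<0$ that is $Q$-orthogonal to all affine functions $\ell=a\cdot p+b$. Fix a compact set $K\subset\reg\Sigma$ that contains $\operatorname{spt}\psi$ and an open set where $A\ne0$. Outside $K$ we have $j_p\le1$. On $K$ we expand \eqref{area}, using $S=-\delta L\psi+O(\delta^2)$. This gives
\begin{multline*}
F[\{u_a=b\}]\le\big(1-\tfrac{b^2}4\big)F[\Sigma]+\tfrac{\delta^2}2Q(\psi)-\tfrac12\int_K|A|^2\ell^2d\sigma\\
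+O\big((\delta+|a|+|b|)^3\big).
\end{multline*}
The quadratic part is negative definite. This proves the first bound for $(a,b)$ in a fixed neighborhood of $0$.

It remains to consider sequences with $\delta\to0$ along which $(a,b)$ stays away from $0$. If $b$ stays away from $0$, we gain the factor $e^{-b^2/4}$. Otherwise we may assume that $a$ has a nonzero limit. By analyticity, for this limit there is a nonempty open set on which $A\ne0$, $a\cdot p\ne0$ and $a\cdot\nu\ne1$. There $\limsup j_p(s_p)<1$. In both cases the upper limit of \eqref{area} is less than $F[\Sigma]$.

(2) For $h\ge0$ let $\hat h(x)=\sup_{|v|\le7}h(x+v)$. We claim that
\begin{equation}\label{displace}
\int_{\{u_a=b\}}h\rho\le C\int_{\Sigma_\delta}\hat h\rho+C\int\hat h\,d\gamma.
\end{equation}
The point $L_a(p,0)$ has height $-\Gamma\alpha p_e$. If this is within distance $1$ of $b$, then $|y-p|\le1+(\Gamma-1)|p_e|\le7$. These generators are accounted for by the first term. Follow each of the remaining generators from height $b$ towards $s=0$ for one unit of height. By \eqref{unimodal} the weighted Jacobian decreases at most by an absolute factor, so the coarea formula gives the second term.

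Now take $h=P_1g$, and let $q'$ be the exponent dual to $q>1$. Since $\Ent[\Sigma_\delta]\le2$, the formulas \eqref{G2} and \eqref{G4} bound the right side of \eqref{displace} by $e^{Cq}\|g\|_{L^{q'}(\gamma_2)}$. Duality and \eqref{G4} give the assertion.
\end{proof}

\subsection{The descending flow}
We have no dimension-free bound for the entropy of these level sets. Property (2) will replace it, in the following form.

\begin{definition}[dominated flow]
A boundary flow on $[-1,0)$ is \emph{dominated} if there is a function $f\ge e$ with $\int f^qd\gamma\le e^{C_0q^2}$ for all $q\ge1$, such that
\[
F_{x,r}[\mu_t]\le P_{1+t+r}f(x)\qquad\text{for }-1\le t<t+r\le0.
\]
Here $C_0$ is an absolute constant, determined by the next proof.
\end{definition}

\begin{proposition}[descent]\label{desc}
Suppose that $\Sigma$ is not a cylinder, and let $\eta>0$. Then there is a dominated flow with $F(\tau)\le F[\Sigma]$ whose density $\Theta$ at the origin satisfies $1<\Theta<F[\Sigma]$. Moreover, with $\beta=F[\Sigma]-\Theta$ and for some $(a,b)$,
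\begin{equation}\label{drift}
\gamma(\bar\Omega_\tau\triangle\bar\Omega_{\tau'})^2\le\beta|\tau-\tau'|,\qquad\gamma(\bar\Omega_0\triangle\Omega_{a,b})\le\eta+\sqrt\beta.
\end{equation}
\end{proposition}

\begin{proof}
Fix a small $\delta$ and then a large $R$. For $|a|\le1$ and $|b|\le4$ let $v=\max(u_a-b,|x|-R)$. For small $\ell>0$ we solve the Allen--Cahn equation
\[
u_t=\Delta u+2\ell^{-2}u(1-u^2),\qquad u(\cdot,-1)=\tanh(v/\ell).
\]
We use the following known facts. Since $|Dv|\le1$, the energy measures
\[
\tfrac38\big(\ell|Du|^2+\ell^{-1}(1-u^2)^2\big)dx
\]
satisfy Huisken's monotonicity formula. The renormalized dissipation is at least $\frac34\int\ell e^{\tau/2}\bar u_\tau^2\rho$, see \cite{Il}. As $\ell\to0$, the measures subconverge for $t>-1$ to an integral Brakke flow \cite{Il,To}. The sets $\{u<0\}$ subconverge to sets $\Omega_t$ that are continuous in $L^1$ and satisfy $|D1_{\Omega_t}|\le\mu_t$. For almost every $t$, the multiplicity is odd precisely on the reduced boundary \cite{TT}.

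Such a limit is a boundary flow. Indeed, a tangent flow at a point of density one is a plane for negative times, and it bounds a halfspace by the parity statement. By the continuity of the sets it cannot vanish at time zero, so Brakke's regularity theorem applies.

By the coarea formula, the initial energy measure is the average of the area measures of the sets $\{v=c\}\subset\{u_a=b+c\}\cup\partial B_{R+c}$, with weight $\frac3{4\ell}\cosh^{-4}(c/\ell)$. By Lemma \ref{levels} (level sets), the Gaussian energy is therefore bounded by a number less than $F[\Sigma]$. On the boundary of the parameter domain it is at most $1+o(1)$ as $R\to\infty$ and $\ell\to0$.

Call a function \emph{balanced} if it is orthogonal in $L^2(\gamma)$ to all affine functions. Halfspaces are the only Gaussian isoperimetric sets \cite{CK}. So by compactness there is $c_n>0$ such that balanced functions have Gaussian energy at least $1+c_n$, provided the interface width is small. Given $\tau_1$, take $\ell$ so small that this applies for $0\le\tau\le\tau_1$. For these $\tau$, the map
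\[
(a,b)\mapsto\int\bar u(x,\tau)\,(x,1)\,d\gamma\in\R^{n+2}
\]
has no zeros on the boundary of the parameter domain. At $\tau=0$, its first component has negative inner product with $a$ when $|a|=1$, and its last component has the sign of $-b$ when $|b|=4$. Hence its degree is nonzero, and some solution is balanced at time $\tau_1$.

Let $\tau_1\to\infty$ and $\ell\to0$. We obtain a boundary flow with $1+c_n\le\Theta<F[\Sigma]$. The first inequality in \eqref{drift} follows by applying Cauchy--Schwarz to $\int(1-\bar u^2)|\bar u_\tau|\rho$, and it holds up to the initial time. If $\delta$ is small and $R$ is large, then the initial set is $\eta$-close to some $\Omega_{a,b}$.

The initial measure $\mu_{-1}$ has compact support and satisfies the bound in Lemma \ref{levels}(2). For $-\frac12\le t<t+r\le0$, monotonicity gives
\[
F_{x,r}[\mu_t]\le\sqrt2\,P_{1/2+t+r}\big(F_{\cdot,1/2}[\mu_{-1}]\big)(x).
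\]
Restricting to $t\ge-\frac12$ and dilating by $\sqrt2$ proves the proposition.
\end{proof}

\begin{corollary}[regular points]\label{gap}
Non-flat shrinkers have $F>\sqrt2$. Hence, in a boundary flow, all points of density at most $\sqrt2$ are regular.
\end{corollary}

\begin{proof}
If there are non-flat shrinkers with $F<3/2$, then by Allard's theorems one of them has least entropy. By Proposition \ref{desc} (descent) it is a cylinder.
\end{proof}

\section{Dimension-free tools}\label{tools}

\subsection{A logarithmic Sobolev inequality with curvature term}
For a symmetric $n\times n$ matrix $N$ let $\mathfrak d(N)=e^{n-\tr N}\det N$ if $N\ge0$, and $\mathfrak d(N)=0$ otherwise. Put
\[
J(A)=\sup_N\int_\R\mathfrak d(N+sA)\,\frac{e^{-s^2/4}}{\sqrt{4\pi}}\,ds.
\]

\begin{lemma}[curvature gain]\label{gain}
There are $\delta_1>0$ and a Lipschitz function $0\le G\le1$ of $A$ such that $J\le e^{-G}$, $G\ge c\min(|A|^2,1)$, and
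\begin{equation}\label{Ggain}
G\ge\tfrac12\log(1+V)+c\tr A^4\qquad\text{if }|V-1|+\|A\|\le\delta_1.
\end{equation}
\end{lemma}

\begin{proof}
It suffices to prove the two lower bounds for $-\log J$ and to patch them together. The first holds because $\mathfrak d(N)\le\exp(-c\min(|N-1|^2,1))$, while $|N+sA-1|\ge|s-s'||A|$ for some $s'$.

For the second, write $p_k=\tr A^k$. By Hadamard's inequality we may assume that $A$ and $N=1+E$ are diagonal. Denote the integral by $J_E$. In what follows, $o(\cdot)$ refers to $|E|+|V-1|+\|A\|\to0$. The range $|s|>\|A\|^{-1/2}$ contributes $o(\|A\|^4)=o(p_4)$. On the remaining range, $\log\mathfrak d(N+sA)+\frac12s^2p_2$ is $o(1+s^2)$, and it equals
\[
-sE\cdot A+\tfrac13s^3p_3-\tfrac12|E|^2+s^2E\cdot A^2-\tfrac14s^4p_4+(1+s^4)\,o(|E|^2+p_4).
\]
The Gaussian $e^{-s^2/4-s^2p_2/2}$ has variance $1+o(1)$, and $p_3^2\le p_2p_4$. Expanding the exponential to second order gives
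\[
\log J_E=-\tfrac12\log(1+V)+q+o(|E|^2+p_4),
\]
where
\[
q=-\tfrac12|E|^2+E\cdot A^2-\tfrac34p_4+\tfrac12(E\cdot A)^2-(E\cdot A)p_3+\tfrac56p_3^2.
\]
Up to admissible errors we may take $p_2=\frac12$. Write $E=2tA+E'$ with $E'\perp A$. The part of $A^2$ orthogonal to $A$ has squared norm $p_4-2p_3^2$. Hence
\[
q=-\tfrac12t^2+tp_3-\tfrac12|E'|^2+E'\cdot A^2-\tfrac34p_4+\tfrac56p_3^2\le-\tfrac14p_4+\tfrac13p_3^2\le-\tfrac1{12}p_4.
\]
Also $q\le-c|E|^2+Cp_4$, and therefore $q\le-c(|E|^2+p_4)$. This proves the bound for $E$ in a small fixed ball. If $p_4$ is small, it also shows that $J_E<J_0$ on the boundary of this ball. Since $\log J_E$ is concave in $E$ by Pr\'ekopa's theorem, the bound holds for all $E$.
\end{proof}

\begin{proposition}[logarithmic Sobolev inequality]\label{lsi}
Let $\phi$ be a compactly supported Lipschitz function on a smooth two-sided hypersurface, and let $Z=\int\phi^2d\sigma$. Then
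\begin{equation}\label{LSI}
\int\phi^2\big(\log\phi^2+G(A)\big)d\sigma-Z\log Z\le\int\big(4|\nabla\phi|^2+S^2\phi^2\big)d\sigma.
\end{equation}
In particular, by Jensen's inequality,
\begin{equation}\label{FK}
\log\frac1{\sigma(\phi\ne0)}\int\phi^2d\sigma\le\int\big(4|\nabla\phi|^2+S^2\phi^2\big)d\sigma.
\end{equation}
\end{proposition}

\begin{proof}
We follow \cite{Br}, but keep the factor $\mathfrak d$. By extension and approximation we may assume that the hypersurface is closed and connected, and that $\phi>0$. Put $g=\phi^2\rho/Z$. Choose the constant $\alpha$ such that
\[
\operatorname{div}(g\nabla u)=g\big(\log g-|\nabla\log g|^2-H^2+G+\alpha\big)
\]
has a solution $u$. Minimizing $u-w\cdot x$, we see that every $w\in\R^{n+1}$ has the form $\nabla u+y\nu$ with $\nabla^2u+yA\ge0$. The Jacobian of this map is
\[
\det(\nabla^2u+yA)=e^{\Delta u+yH-n}\,\mathfrak d(\nabla^2u+yA).
\]
Moreover $\Delta u\le\log g-H^2+G+\alpha+\frac14|\nabla u|^2$. Substituting $y=2H+s$, we get
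\[
1=\gamma(\R^{n+1})\le(4\pi)^{-n/2}e^{\alpha-n}\int g\,e^GJ(A)\le(4\pi)^{-n/2}e^{\alpha-n}.
\]
By the choice of $\alpha$, this says that
\[
\int g\big(\log g+G+n+\tfrac n2\log4\pi\big)\le\int g\big(|\nabla\log g|^2+H^2\big).
\]
Since $\int x\cdot\nabla g=-\int g(n-Hx\cdot\nu)$, this is \eqref{LSI}.
\end{proof}

\subsection{Local regularity}
Fix $\eps\in(0,\frac12)$. An \emph{admissible flow} is either a dominated flow, considered for $\tau\ge\tau_\eps:=C\log(1/\eps)$ with a large $C$, or an ancient boundary flow of entropy at most $2$. In both cases Jensen's inequality gives
\begin{equation}\label{Lq}
\|F_{\cdot,s}[\bar\mu_\tau]\|_{L^q(\gamma_{1-s})}\le e^{C_0q}\qquad(0<s<1,\ q\ge1).
\end{equation}
Together with \eqref{G4}, for $h\ge0$ and $p>1$ this yields
\begin{equation}\label{transfer}
\int P_rh\,d\sigma\le C(r,p)\|h\|_{L^p(\gamma_{1+r})}.
\end{equation}

\begin{proposition}[cutoff function]\label{cutoff}
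There is an absolute $\eps_1>0$ with the following property, where $s_0=(\eps_1/100)^2$. On every admissible flow there is a function $0\le\chi\le1$, compactly supported in the regular part at each time, such that
\[
|\nabla\chi|+|\Box\chi|+|A|+|\nabla A|\le C\qquad\text{on }\operatorname{spt}\chi.
\]
Outside a set of $\sigma$-measure at most $\eps$, we have $\chi=1$ at all points $(x,t)$ of the unrenormalized flow with $F_{x,s_0|t|}[\mu_{(1+s_0)t}]\le1+\eps_1/2$. In the ancient case, the exceptional set does not contain $x=0$.
\end{proposition}

\begin{proof}
\emph{Step 1: a smooth majorant.} In the ancient case put $\Xi=0$. For a dominated flow and $-\frac12\le t<0$, put
\[
h_k=\log P_{1+t}(f^{2^k}),\qquad\Xi=\sum_{k\ge0}8^{-k}h_k.
\]
Consider the probability measure proportional to $f^{2^k}(y)\gamma_{1+t}(y-x)$. By \eqref{G2}, the function $e^{v\cdot(y-x)}$ has mean at most $\exp(h_{k+1}/2+C|v|^2)$. So the second moment of $y-x$ in any direction is at most $Ch_{k+1}$, which gives
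\[
|Dh_k|^2+\|D^2h_k\|\le Ch_{k+1}.
\]
Also $(\partial_t-\Delta_{\R^{n+1}})h_k=|Dh_k|^2$. Summing, we obtain
\begin{equation}\label{Xi}
|D\Xi|^2+\|D^2\Xi\|+|(\partial_t-\Delta_{\R^{n+1}})\Xi|\le C\Xi,\qquad\int\Xi\,d\gamma_{|t|}\le2C_0.
\end{equation}
The series converge locally uniformly, since locally $h_k=O(4^k)$. For small $|t|$, the first bound gives $\Xi(\cdot,t)\le2P_{|t|}\Xi(\cdot,2t)$. By the Poincar\'e inequality, $\Xi(\cdot,2t)$ has variance at most $C|t|$ with respect to $\gamma_{2|t|}$. Thus \eqref{transfer} yields
\[
\sigma(\Xi>5C_0)\le Ce^{-\tau/2}\le\eps/2.
\]

\emph{Step 2: the cutoff.} Let $\bar F(x,t)$ be a smooth average of $F_{x,s|t|}[\mu_{(1+s)t}]$ over $s\in[s_0/2,s_0]$. Choose $R\ge n$ such that $\sigma(|x|>R/2)\le\eps/2$ at all times, and put
\[
\Phi=\frac{\bar F-1}{\eps_1}+\frac\Xi{20C_0}+\frac{|x|^2}{R^2|t|}.
\]
On the support of the flow all three terms are nonnegative. Where $\Phi\le4$, the Gaussian areas in the definition of $\bar F$ remain bounded when the center moves by $\sqrt{|t|}$. Indeed, in the dominated case they are at most $e^\Xi$, and $\sqrt\Xi$ is Lipschitz. As in Step 1, this bounds their first and second directional derivatives. Now $U=F_{x,t-t'}[\mu_{t'}]$ satisfies
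\[
(\partial_t-\Delta)U=D^2U(\nu,\nu)+\frac U{2(t-t')}.
\]
Hence $|\nabla\Phi|+|\Box\Phi|\le C(\eps_1)$ on $\{\Phi\le4\}$. By Corollary \ref{gap} (regular points), all points of this set are regular. Let $\chi$ be a smooth function of $\Phi$ that equals $1$ for $\Phi\le1$ and $0$ for $\Phi\ge2$.

\emph{Step 3: the curvature bound.} Given $\tau_1$, consider $\varphi=(4-\Phi)_+(\tau-\tau_1+1)$ for $\tau_1-1\le\tau\le\tau_1$. Let $|A|\varphi$ attain its maximum $M$ at $X$, and suppose that $M$ is large. Dilate the unrenormalized flow so that $|A|(X)=1$.

Let $\psi$ be a smooth function of $\varphi/\varphi(X)$ that equals $1$ above $\frac34$ and $0$ below $\frac12$. On its support, before the time of $X$, we have $|A|\le2$. Moreover $|\nabla\psi|^2+|(\partial_t-\Delta)\psi|\le\omega$, where $\omega=C(\eps_1)M^{-2}$. Let $\sigma'$ be the Gaussian measure centered at $X$, on the time slice lying $r$ before $X$. For $r\le\frac1{66}$ its mass is at most $1+4\eps_1$, and the monotonicity formula gives
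\[
\int\psi^2|A|^2d\sigma'\ge\tfrac13,\qquad\int(1-\psi^2)\,d\sigma'\le4\eps_1+C\omega.
\]
Choose $r\in[\frac1{132},\frac1{66}]$ at which the renormalized dissipation is at most $8\eps_1$. Apply \eqref{LSI} at this center and scale with $\phi=\psi$. Since $-\psi^2\log\psi^2\le1-\psi^2$, we obtain $c\le C(\eps_1+\omega)$, where $c$ and $C$ do not depend on $\eps_1$. Fixing $\eps_1$ small, we conclude that $M\le C$. Thus $|A|\le C$ on $\{\Phi\le3\}$.

Finally, by \eqref{evol} and \eqref{evol2}, for a large absolute $K$ the function $u=(K+|A|^2)|\nabla A|^2$ satisfies $\Box u\le-cu^2+C$ there. The maximum principle, with a cutoff in $\Phi$ and $\tau$, gives $|\nabla A|\le C$ on $\{\Phi\le2\}$.
\end{proof}

\section{Fine analysis near quadrics}\label{fine}

Throughout this section we consider an admissible flow with $1\le F(\tau)\le\sqrt2+\eps$. We write
\[
\beta=\sqrt2+\eps-F(\tau),\qquad D=\int\chi^2S^2d\sigma,\qquad m=\sigma(\chi<1)
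\]
for the entropy deficit, the dissipation, and the mass of the bad set. Note that $d\beta\ge D\,d\tau$.

\subsection{The excess}
Let $\zeta=Bx+z$ be an affine vector field with $B$ symmetric. Put $\xi=2\zeta/(1+|\zeta|^2)$, so that $|\xi|\le1$ and $|D\xi|\le2|B|$. The measure
\[
\mu_\zeta=\bar\mu_\tau-(\xi\cdot\nu)|D1_{\bar\Omega_\tau}|
\]
lies between $0$ and $2\bar\mu_\tau$. On the regular part its density is $|\nu-\zeta|^2/(1+|\zeta|^2)$.

\begin{definition}[excess]
The \emph{tilt} relative to $\zeta$ is
\begin{equation}\label{tilt}
T_\tau(\zeta)=F[\mu_\zeta]=F(\tau)-\sqrt{4\pi}\int_{\bar\Omega_\tau}\dv\xi\,d\gamma,
\end{equation}
and the \emph{excess} is
\[
\T(\tau)=\inf_\zeta\Big(T_\tau(\zeta)+\tr B^4+(2|B|^2-1)^2+|z|^4\Big).
\]
For a shrinker we write $\T[\Sigma]$. We call $\zeta$ a \emph{model} if $2|B|^2+|z|^2=1$.
\end{definition}

In a fixed dimension, $\T$ is upper semicontinuous under convergence of the sets and of $F$. A polynomial $p$ of degree at most two satisfies $p^2\le P_1(p-\Delta_{\R^{n+1}}p)^2$. So \eqref{transfer} gives $\|\zeta\|_{L^2(\sigma)}\le C(|B|+|z|)$ and
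\begin{equation}\label{moment}
\int\big(|\zeta|^2-2|B|^2-|z|^2\big)^2d\sigma\le C\big(\tr B^4+|Bz|^2\big).
\end{equation}
By the first of these bounds, if $\T(\tau)$ is small, then there is a model $\zeta=Bx$ with
\begin{equation}\label{normalize}
T_\tau(\zeta)+\|B\|\le C\T(\tau)^{1/4}.
\end{equation}

Next, consider a sequence of models with $\|B\|\to0$. Let $q=\frac12x\cdot Bx-\tr B$, and let $e$ be any unit vector. Then $|\zeta|\to1$ and $\dv\xi+q+\frac12z\cdot x\to0$ in $L^1(\gamma)$. Computing characteristic functions in an eigenbasis of $B$, we see that
\begin{equation}\label{clt}
\begin{gathered}
\text{$q$ and $x_e$ are asymptotically independent centered}\\
\text{Gaussians, with variances $2|B|^2$ and $2$.}
\end{gathered}
\end{equation}
In particular, by \eqref{tilt},
\begin{equation}\label{Fz}
F(\tau)\le T_\tau(\zeta)+\sqrt{2-|z|^2}+o(1).
\end{equation}

\begin{lemma}[bad set]\label{bad}
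Let $h=\log(1+s_0)$. If $|B|\le1$ and $\tau-2h\le\tau'\le\tau-h$, then
\[
m(\tau)\le C\,T_{\tau'}(\zeta)^{1+c}+\eps.
\]
\end{lemma}

\begin{proof}
We first claim that for all $x$ and $r$,
\begin{equation}\label{calib}
F_{x,r}[\bar\mu_{\tau'}]\le1+11\sqrt r\,|B|+F_{x,r}[\mu_\zeta].
\end{equation}
To see this, apply the divergence theorem to the flux of $\xi$, weighted by the Gaussian with center $x$ and scale $r$. Split $\xi$ into its Gaussian mean and a remainder. The mean contributes at most $1$. By \eqref{G1}, the remainder contributes at most $\sqrt{32\pi r}\,|B|$.

Rescale so that $\tau'=0$, and put $r=1-e^{-\tau}\le2s_0$. By \eqref{calib}, monotonicity, and Proposition \ref{cutoff} (cutoff function),
\[
m(\tau)\le\eps+\sigma\big(F_{\cdot,r}[\mu_\zeta]\ge\eps_1/4\big)\le\eps+C\int(P_r\mu_\zeta)^2d\sigma,
\]
where $\sigma$ is viewed on the unrenormalized slice at time $r-1$. Let $g=P_{r/3}\mu_\zeta$. By Jensen's inequality, \eqref{transfer} and \eqref{G3}, there are absolute exponents $p<2<q$ such that
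\[
\int(P_r\mu_\zeta)^2d\sigma\le C\|P_{r/3}g\|^2_{L^q(\gamma_{1-2r/3})}\le C\|g\|^2_{L^p(\gamma_{1-r/3})}.
\]
The $L^1(\gamma_{1-r/3})$-norm of $g$ is at most $T_{\tau'}(\zeta)$, and all its higher norms are bounded by \eqref{Lq}. Since $2/p>1$, interpolation proves the lemma.
\end{proof}

\subsection{Evolution of the tilt}
We evolve models by the equations
\begin{equation}\label{ode}
\dot B=(|B|^2-\tfrac12)B,\qquad\dot z=|B|^2z.
\end{equation}
These preserve the class of models, do not increase $\|B\|$, and give $\Box\zeta=|B|^2\zeta$. Let $\theta$ be an upper bound for $\|B\|$, and put
\[
w=\nu-\zeta,\qquad E=\int\chi^2|w|^2d\sigma.
\]
By \eqref{moment} we have $\int\big||\zeta|^2-1\big|\,d\sigma\le C\theta$. Hence
\begin{equation}\label{TE}
T_\tau(\zeta)\le E+2m,\qquad E\le2T_\tau(\zeta)+C\theta.
\end{equation}
From \eqref{evol} we compute
\[
\Box|w|^2=-2|\nabla w|^2+(|A|^2+|B|^2)|w|^2+(|A|^2-|B|^2)(1-|\zeta|^2).
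\]
Together with \eqref{mono}, this gives
\begin{equation}\label{dE}
\dot E\le\int\chi^2\Big((|A|^2+\tfrac12)|w|^2-2|\nabla w|^2-S^2|w|^2\Big)d\sigma+C(m+\theta).
\end{equation}
Note that $|\nabla w|\ge|A-B^T|$, where $B^T$ is the restriction of $B$ to the tangent space.

\begin{lemma}[stability on bounded intervals]\label{stab}
Let $\zeta$ be a model evolving by \eqref{ode} on $[\tau_0,\tau_1]$, and let $\eta=E(\tau_0)+\theta+\sup m$. Then, for $\tau_0+1\le\tau\le\tau_1$,
\[
E+\int\chi^2|A-B^T|^2d\sigma+\int_{\tau_0+1}^{\tau_1}\!\int\chi^2|\nabla A|^2d\sigma\,d\tau\le C'\eta,
\]
where $C'$ depends only on $\tau_1-\tau_0$.
\end{lemma}

\begin{proof}
Let $u=|A-B^T|^2$. Gronwall's lemma and \eqref{dE} bound $E$ and $\iint\chi^2u$. In an evolving orthonormal frame,
\[
\Box B^T=(\dot B)^T+A^2B^T+B^TA^2-2B(\nu,\nu)A^2,
\]
and $|\nabla B^T|\le2\theta|A|$. Thus $\Box u\le-|\nabla A|^2+Cu+C\theta$ on $\operatorname{spt}\chi$. Now integrate \eqref{mono} for $\chi^2u$, starting from a time in $[\tau_0,\tau_0+1]$ at which $\int\chi^2u\,d\sigma\le C'\eta$.
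\end{proof}

\begin{lemma}[almost sharp Poincar\'e inequality]\label{poinc}
For every $\kappa>0$ there is $\delta>0$ with the following property. Suppose that at some time
\[
|F-\sqrt2|+m+D+\int\chi^2\big(|V-1|+\|A\|\big)d\sigma\le\delta.
\]
Then every vector-valued Lipschitz function $f$ with $\int\chi^2f\,d\sigma=0$ satisfies
\[
\int\chi^2\big(|A|^2+\tfrac12-\kappa\big)|f|^2d\sigma\le\int\chi^2\big(2|\nabla f|^2+\tfrac12S^2|f|^2\big)d\sigma+C\mathcal R(f),
\]
where $\mathcal R(f)=\int_{\{0<\chi<1\}}(|f|^2+|\nabla f|^2)\,d\sigma$.
\end{lemma}

\begin{proof}
Let $Z=\int\chi^2d\sigma$, $\varpi=\chi^2\sigma/Z$ and $U=(\log Z-G)_+$. Then $U\le1$, and $\int U\,d\varpi\le C\delta$ by \eqref{Ggain}. Inequality \eqref{LSI} for $\phi=\chi\psi$ gives
\begin{equation}\label{LSI2}
\int\psi^2\log\frac{\psi^2}{\int\psi^2d\varpi}\,d\varpi\le\int\big(4|\nabla\psi|^2+(S^2+U)\psi^2\big)d\varpi+C\mathcal R(\psi).
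\end{equation}
We may assume that $f$ is scalar and that $\int f^2d\varpi=1$. Since $|A|\le C$, we may also assume that the right side of the assertion is bounded by an absolute constant. Taking $\psi=f$, we find $\int_{|f|>K}f^2d\varpi\le C/\log K$.

Choose $K=K(\kappa)$ large. Then the truncation $f_K$ of $f$ at $\pm K$ has variance at least $1-\kappa/4$. Moreover, $\int(|A|^2-\frac12)f^2d\varpi\le\kappa/4$ for small $\delta$. Taking $\psi=1+tf_K$ in \eqref{LSI2} gives
\[
2t^2\operatorname{Var}_\varpi f_K-CK^3t^3\le4t^2\int|\nabla f|^2d\varpi+C\delta+Ct^2\mathcal R(f).
\]
Choosing first $t$ and then $\delta$ small proves the lemma.
\end{proof}

\subsection{The improvement theorem}

\begin{theorem}[excess improvement]\label{improve}
There are absolute constants $\eps_*,\kappa>0$ with the following property. If $\eps\le\eps_*$ and $\T\le\eps_*$ on an interval $I$, then for $[\tau,\tau+1]\subset I$,
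\[
\int_\tau^{\tau+1}(\T+\beta)\le C\big(\eps+e^{-\kappa\operatorname{dist}(\tau,\partial I)}\big).
\]
\end{theorem}

\begin{proof}
We work at distance at least $2$ from $\partial I$. By $o(1)$ we denote quantities that tend to zero with $\eps_*$. Put $v=V-1$ and
\[
\mathfrak e=v^2+\tr A^4+|\nabla A|^2,\qquad\mathcal E=\int\chi^2\mathfrak e\,d\sigma.
\]
By Lemma \ref{bad} (bad set),
\begin{equation}\label{delay}
m(\tau)\le o(1)\int_{\tau-1}^\tau\T+\eps.
\end{equation}
By \eqref{normalize}, \eqref{TE} and Lemma \ref{stab}, we have $\int\chi^2(|v|+\|A\|)\,d\sigma=o(1)$.

Fix a small absolute $\delta_2\le\delta_1$. Let $\mathcal N=\{\chi=1,\ |v|+\|A\|\le\delta_2\}$, and let $m'$ be the $\sigma$-measure of its complement. Apply \eqref{FK} to $\chi$ times a Lipschitz function of $|v|+\|A\|$ that vanishes below $\delta_2/2$ and equals $1$ above $\delta_2$. Its support has measure $o(1)$, so
\begin{equation}\label{mprime}
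m'\le2m+o(1)(\mathcal E+D).
\end{equation}

\emph{Step 1: a Lyapunov function.} Let $\Psi$ be a smooth function of $v$ with $|\Psi|\le2\delta_2$, and with $\Psi=-v+\frac7{10}v^2$ for $|v|\le\delta_2$. On $\mathcal N$,
\[
\Box\Psi=\big(-1+\tfrac75v\big)\big(v+v^2-4|\nabla A|^2\big)-\tfrac75|\nabla V|^2.
\]
By \eqref{kato} we have $|\nabla V|^2\le(\frac83+C\delta_2)|\nabla A|^2$. Let $\mathcal G=4(G-\log\sqrt2)$. Since $4-\frac75\cdot\frac83=\frac4{15}$, and by \eqref{Ggain}, on $\mathcal N$ we have
\[
\Box\Psi\ge-v+0.39v^2+0.2|\nabla A|^2,\qquad\mathcal G\ge v-0.26v^2+c\tr A^4.
\]
Thus, for both choices $\iota=\pm\frac1{100}$,
\[
\Box\Psi\ge\iota\Psi+c\,\mathfrak e-(1-\iota)\mathcal G\qquad\text{on }\mathcal N.
\]
Next we apply \eqref{LSI} with $\phi=\chi$. Since $Z\le F$ and $Z\ge1-o(1)$, we have $Z\log(Z/\sqrt2)\le2\eps-\beta/2$. Hence
\[
\int\chi^2\mathcal G\,d\sigma\le8\eps-2\beta+4D+Cm.
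\]
So by \eqref{mono}, the quantity $y=\int\chi^2\Psi\,d\sigma$ satisfies
\[
\dot y\ge\tfrac1{100}|y|+c\,\mathcal E+\tfrac32\beta-\tfrac92D-C(\eps+m').
\]
Put $Y=y+5\beta$. Using $d\beta\ge D\,d\tau$ and \eqref{mprime}, we conclude that
\begin{equation}\label{lyap}
dY\ge\big(c(|Y|+\mathcal E+D+\beta)-C(\eps+m)\big)\,d\tau.
\end{equation}

\emph{Step 2: recovering the excess.} We claim that $\T\le C\eta$, where $\eta=\mathcal E+D+\beta+m+\eps$. We may assume that $\eta$ is so small that Lemma \ref{poinc} applies with parameter $\frac14$.

View $A$ as a symmetric $(n+1)\times(n+1)$ matrix, and let $B$ be its mean with respect to $\chi^2\sigma$. The gradient of this matrix has squared norm $|\nabla A|^2+2\tr A^4$. Therefore $\int\chi^2|A-B|^2d\sigma\le C\eta$. It follows that $(2|B|^2-1)^2\le C\eta$, and $\tr B^4\le C\eta$ by convexity.

Let $\Pi$ be the nearest point projection onto the ball of radius $2$. By \eqref{moment} we have $\sigma(|Bx|>2)\le C\eta$. So the bounded function $\nu-\Pi(Bx)$ has Dirichlet energy at most $C\eta$ on $\operatorname{spt}\chi$. Let $z$ be its mean. A second application of Lemma \ref{poinc} gives $T_\tau(\zeta)\le C\eta$ for $\zeta=Bx+z$. In particular $\big||\zeta|-1\big|\le C\sqrt\eta$ on a set of measure at least $\frac12$. Then \eqref{moment} yields $|z|^2\le C(\eta^{1/2}+\eta^{1/4}|z|)$, that is, $|z|^4\le C\eta$. This proves the claim.

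\emph{Step 3: integration.} Combining Step 2 with \eqref{lyap} and \eqref{delay}, we get
\[
dY\ge\Big(c(|Y|+\T+\beta)-o(1)\int_{\tau-1}^\tau\T-C\eps\Big)d\tau.
\]
Multiply by $e^{-\kappa|\tau-\tau_0|}$, where $\kappa<c$, and integrate by parts. The terms involving $Y$ are absorbed, and so is the delay term if $\eps_*$ is small. Since $Y$ and $\T$ are bounded, the boundary terms are at most $Ce^{-\kappa\operatorname{dist}(\tau_0,\partial I)}$.
\end{proof}

\section{Low entropy shrinkers have small excess}\label{small}

\begin{lemma}[removing the boost]\label{unboost}
Consider a sequence of non-flat shrinkers $\Sigma$, in arbitrary dimensions, with $F[\Sigma]\to\sqrt2$. Suppose there are sets $\Omega'=\Omega_{a,b}$ and models $\zeta=Bx$ with $\|B\|\to0$ such that
\[
\sqrt{4\pi}\int_{\Omega'}\dv\xi\,d\gamma\ge\sqrt2-o(1).
\]
Then $\T[\Sigma]\to0$.
\end{lemma}

\begin{proof}
By \eqref{clt} we have $\sqrt{4\pi}\int q_-\,d\gamma\to\sqrt2$. So the hypothesis forces $\gamma(\Omega'\triangle\{q<0\})\to0$. In particular $\Omega'$ is not a halfspace, and thus $|a|<1$.

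Let $\sigma'=\rho|D1_{\Omega'}|$, and let $\nu'$ be the outward normal. By \eqref{area}, the mass of $\sigma'$ is at most $e^{-b^2/4}F[\Sigma]$. Hence $b\to0$, and $\nu'-\zeta\to0$ in $\sigma'$-measure. Write $a=\alpha e$. For $\psi\in C_c^1(\R^3)$, evaluated at $(q,x_e,\zeta_e)$, the divergence theorem and \eqref{clt} give
\begin{multline*}
\int\psi\,d\sigma'=\sqrt{4\pi}\int_{\{q<0\}}(\partial_1\psi-q\psi)\,d\gamma+o(1)\\
=\sqrt2\int\psi(0,x_e,0)\,d\gamma+o(1).
\end{multline*}
Thus $q\to0$ and $\nu'_e\to0$ in $\sigma'$-measure. Moreover $\sigma'(x_e<-1)\to\sqrt2P$, where $P=\gamma(x_e<-1)$.

Suppose that $\alpha\ge3t_0>0$ along a subsequence. Let $y$ be a point of the reduced boundary with $y_e<-1$. A generator through $(y,b)$ has direction $(\nu',1)$. For $0\le t\le t_0$, its parameter at height $b+t$ is
\[
s=\Gamma\big(b+t+\alpha(y_e+t\nu'_e)\big)<0.
\]
So these segments run towards $s=0$. They are disjoint, and $j_p$ increases along them. Also, for $y$ outside a set of $\sigma'$-measure $o(1)$,
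\[
q(y+t\nu')=t+o(1),\qquad(y+t\nu')_e=y_e+o(1).
\]
We bound the $\gamma$-measure of the union of these segments from below by the coarea formula, and from above by \eqref{clt}. This gives
\[
\sqrt2P\int_0^{t_0}\frac{e^{-t^2/4}}{\sqrt{4\pi}}\,dt\le P\int_0^{t_0}\frac{e^{-t^2/2}}{\sqrt{2\pi}}\,dt,
\]
which is false. Hence $a\to0$.

Finally, $|u_a-d|\le C\alpha(|x_e|+|u_a|)$, and the distribution of $u_a$ has bounded density by \eqref{area}. So $\gamma(\Omega\triangle\Omega')\to0$. Since $\dv\xi$ is bounded in $L^2(\gamma)$ by \eqref{G1}, the assertion follows from \eqref{tilt}.
\end{proof}

\begin{theorem}[small excess]\label{smallex}
If $\eps>0$ is less than an absolute constant, then every non-flat shrinker with $F[\Sigma]\le\sqrt2+\eps$ satisfies $\T[\Sigma]\le C\eps$.
\end{theorem}

\begin{proof}
By Theorem \ref{improve} (excess improvement), $\T[\Sigma]\le\eps_*$ implies $\T[\Sigma]\le C\eps$. Suppose that in some dimension there are non-flat shrinkers with $F\le\sqrt2+\eps$ and $\T\ge\eps_*$. They form a compact set, by Corollary \ref{gap} and the upper semicontinuity of $\T$. Let $\Sigma$ be one of least entropy. It is not a cylinder, since $\T[S^k\times\R^{n-k}]\le2/k$ and $k$ would have to be large.

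Apply Proposition \ref{desc} (descent) with $\eta=\eps$. By Corollary \ref{gap}, the resulting flow satisfies $\sqrt2\le F(\tau)\le\sqrt2+\eps$. Its tangent flows at the origin have excess at most $C\eps$, by the choice of $\Sigma$. Hence
\[
\tau_*=\inf\{\tau\ge\tau_\eps:\T\le\eps_*\text{ on }[\tau,\infty)\}
\]
is finite. By Theorem \ref{improve}, there is a time $\tau_1\in[\tau_*,\tau_*+C\log(1/\eps)]$ with $\T(\tau_1)\le C\eps$. For $|B|\le1$, the formulas \eqref{tilt}, \eqref{drift} and \eqref{G1} give
\[
|T_\tau(\zeta)-T_{\tau_1}(\zeta)|\le\eps+C\big(\eps|\tau-\tau_1|\big)^{1/4}.
\]
Thus $\T\le\eps_*$ on $[\tau_*-1,\tau_1]$ if $\eps$ is small. It follows that $\tau_*=\tau_\eps$, and so $\tau_1\le C\log(1/\eps)$.

Using \eqref{normalize} at time $\tau_1$, and \eqref{drift} once more, we find a model $\zeta=Bx$ with $\|B\|\le C\eps^{1/4}$ and
\[
\sqrt{4\pi}\int_{\Omega_{a,b}}\dv\xi\,d\gamma\ge\sqrt2-\eps^{1/5}.
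\]
By Lemma \ref{unboost} (removing the boost), this contradicts $\T[\Sigma]\ge\eps_*$ once $\eps$ is small.
\end{proof}

\section{The gradient estimate}\label{gradsec}

\begin{proof}[Proof of Theorem \ref{grad}]
Consider a sequence of flows as in the theorem, in arbitrary dimensions, with $\eps\to0$ and with a regular point at the space-time origin $X_0$. It suffices to show that along a subsequence $A(X_0)\ne0$, and that $\|A\|/|A|$ and $|\nabla A|/|A|^2$ tend to zero at $X_0$.

No blowdown is flat, since otherwise the entropy would be $1$. So by Theorem \ref{smallex} (small excess) we have $\T\le\eps_*$ near $\tau=-\infty$. This cannot hold for all $\tau$, by Theorem \ref{improve} and since $F(\tau)\to1$. After dilating, we may assume that $\T\le\eps_*$ on $(-\infty,0)$, but not on $[0,1]$. As $\beta$ is monotone, Theorem \ref{improve} gives
\begin{equation}\label{past}
\beta(\tau)+\int_{\tau-1}^\tau\T\le C(\eps+e^{\kappa\tau})\qquad(\tau\le0).
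\end{equation}

\emph{Step 1: the tilt grows slowly.} Fix a symmetric $\hat B$ with $2|\hat B|^2=1$, and let $\theta=\|\hat B\|$. The family of models
\[
\zeta=\sqrt{1-|z|^2}\,\hat Bx+z,\qquad|z|\le1,
\]
is invariant under \eqref{ode}. Let $E_*(\tau)$ be the minimum of $E$ over this family. It is locally Lipschitz, and its derivative is bounded by the right side of \eqref{dE} at a minimizer. We claim that, as long as $E_*+m+\theta+\eps$ is less than an absolute constant,
\begin{equation}\label{slow}
\dot E_*\le\big(\tfrac\kappa{16}+C(D+\beta)\big)E_*+C(m+\theta).
\end{equation}
Let $\delta_3$ be a small absolute constant. If $D+\beta\ge\delta_3$ or $\int\chi^2|\nabla w|^2d\sigma\ge\delta_3$, then \eqref{slow} is immediate from \eqref{dE}. Otherwise $|z|$ is small by \eqref{Fz}, and $A$ is close to $B^T$ in the mean. So Lemma \ref{poinc} applies with parameter $\kappa/32$.

Let $\bar w$ be the mean of $w$. We compare the minimizer $z$ with $z+\bar w$. In the norm of $L^2(\chi^2\sigma)$ this gives
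\[
\|w\|_2\le\|w-\bar w\|_2+C(|z|+|\bar w|)|\bar w|,
\]
and hence $|\bar w|\le C(|z|+\sqrt{E_*})\sqrt{E_*}$. So $\bar w$ is negligible compared to $\sqrt{E_*}$. Applying Lemma \ref{poinc} to $f=w-\bar w$ and inserting the result into \eqref{dE} proves \eqref{slow}.

\emph{Step 2: convergence to a model.} Fix $L_1>0$ and then a large $L$. Go so far out in the sequence that $\eps\le e^{-\kappa L}$. By \eqref{past}, \eqref{normalize} and Lemma \ref{bad} (bad set), there are $\tau_0\in[-L-1,-L]$ and $\hat B$ such that
\[
E_*(\tau_0)+\theta+2\eps+\sup_{[\tau_0,\tau_0+h]}m\le\eta:=Ce^{-\kappa L/4}.
\]
Put $\omega(\tau)=\eta\,e^{\kappa(\tau-\tau_0)/8}$. On $[\tau_0,L_1]$ we have $\omega\le C(L_1)e^{-\kappa L/8}$, and $\int(D+\beta)\le C(L_1)$ by \eqref{past}.

Suppose that $m\le\omega$ on $[\tau_0,\tau]$. Then \eqref{slow} gives $E_*\le C(L_1)\omega$ on this interval. By \eqref{TE} and Lemma \ref{bad},
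\[
m\le C(L_1)\omega^{1+c}+\eps\le\omega\qquad\text{on }[\tau_0+h,\tau+h],
\]
provided $L$ is large. By induction, both bounds hold up to time $L_1$. A diagonal argument now yields a choice of $\hat B$ for which $E_*+m+\theta\to0$, locally uniformly in $\tau$.

By \eqref{past} and \eqref{Fz}, there is a fixed time $-L_0<-2$ at which the minimizer has $|z|\le\frac12$. Evolve this model by \eqref{ode}. Along a subsequence, $2|B|^2\to1/(1+ke^\tau)$ for some $k\in[0,\infty)$. By Lemma \ref{stab} (stability on bounded intervals), the quantities
\begin{equation}\label{conv}
E,\qquad\int\chi^2|A-B^T|^2d\sigma,\qquad\int_\tau^{\tau+1}\!\!\int\chi^2|\nabla A|^2d\sigma
\end{equation}
tend to zero locally uniformly for $\tau\ge0$. If $k=0$, then $\T\to0$ on $[0,1]$, contrary to our normalization. Thus $k>0$.

\emph{Step 3: the estimate at $X_0$.} By \eqref{calib}, at some fixed late time $t=-r$ we have $F\le1+\eps_1/2$ far out in the sequence. Apply Proposition \ref{cutoff} with the center $(0,r)$ in place of $X_0$. This gives a cutoff function $\chi_1$ with $\chi_1(X_0)=1$. On the unrenormalized flow, put
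\[
u=|\nabla A|^2+\tr A^4+\big(|A|^2-\tfrac1{2k}\big)^2.
\]
By \eqref{evol} and \eqref{evol2}, $(\partial_t-\Delta)(\chi_1^2u)\le C(r)$ for $-r\le t\le0$. So the monotonicity formula gives
\[
u(X_0)\le\int\chi_1^2u\,d\sigma+C(r)|t|.
\]
Average this over $t\in[-2t',-t']$. By \eqref{conv} and since $m\to0$, the upper limit of the right side is at most $C(r,k)t'$. As $t'$ is arbitrary, $u(X_0)\to0$. This proves the theorem.
\end{proof}

\section{Classification of low entropy shrinkers}\label{class}

\begin{proof}[Proof of Theorem \ref{main}]
Fix a small absolute $\delta>0$, and let $\eps_0$ be given by Theorem \ref{grad} (gradient estimate). Let $\Sigma$ be a non-flat shrinker with $F[\Sigma]\le\sqrt2+\eps_0$. Since $\eps_0$ does not depend on the dimension, we may assume that $\Sigma$ does not split off a line. Applying Theorem \ref{grad} also to blowups at the regularity scale, we see that $|A|\to\infty$ at the singular set.

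\emph{Step 1: two integral inequalities.} Let $W$ be the closure of $C_c^\infty(\reg\Sigma)$ in $H^1(\sigma)$. Simons' identity gives
\[
\mathcal L\log|A|=\tfrac12-|A|^2+\frac{|\nabla A|^2-2|\nabla|A||^2}{|A|^2}.
\]
Multiply by $\phi^2$, integrate by parts, and use $|\nabla A|\le\delta|A|^2$. This yields
\begin{equation}\label{form}
\int(|A|^2-\tfrac12)\phi^2d\sigma\le2\delta\int(|\nabla\phi|^2+\phi^2)\,d\sigma\qquad(\phi\in W).
\end{equation}
In particular $W$ contains $1$, $x_i$, $\nu_i$ and $H$. Applying \eqref{FK} to the parts of $\phi$ above and below a median, we get
\begin{equation}\label{P}
\int\phi^2d\sigma\le C\int|\nabla\phi|^2d\sigma\qquad\text{if }\int\phi\,d\sigma=0.
\end{equation}
Moreover, $W\subset L^2(\sigma)$ is compact, since \eqref{LSI} gives uniform integrability.

\emph{Step 2: a spectral gap.} Let $\mathcal L\phi=-\lambda\phi$, where $\phi\in W$ is nonzero and orthogonal to the affine functions. We claim that $\lambda\ge\frac12+c$.

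View $X=\nabla\phi$ as a map to $\R^{n+1}$. Then $\int X\,d\sigma=\frac12\int\phi x\,d\sigma=0$, and Bochner's formula reads
\[
X\cdot\mathcal LX=(\tfrac12-\lambda)|X|^2-2|AX|^2.
\]
Let $g=\min(1,K/|A|)$. It tends to zero at the singular set, and $|\nabla g|\le\delta|A|g\le\delta K$. So it may be used as a cutoff function. Using $\|A\|\le\delta|A|$, we obtain
\[
\int|\nabla(gX)|^2d\sigma\le\int\big(\lambda-\tfrac12+3\delta^2|A|^2\big)|gX|^2d\sigma.
\]
Apply \eqref{form} to $gX$ and let $K\to\infty$. This shows that $X\in W$ and
\[
\tfrac12\int|\nabla X|^2d\sigma\le\big(\lambda-\tfrac12+C\delta\big)\int|X|^2d\sigma.
\]
The claim now follows from \eqref{P}.

By the claim and \eqref{form}, the form $Q_0(\phi)=\int(|\nabla\phi|^2-|A|^2\phi^2)\,d\sigma$ is positive definite on a subspace of codimension $n+2$. Its kernel contains the $n+1$ independent functions $\nu_i$. Hence \emph{$Q_0$ has index at most one}.

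\emph{Step 3: conclusion.} If $H$ changed sign, then $Q_0$ would be negative definite on the span of $H_+$ and $H_-$. So by (Z1), $\Sigma$ is a cylinder or a cone. Suppose it is a cone, with link $N$ of dimension $k=n-1\ge3$.

We have $Q_0(1)<0$, and so $Q_0(\phi)\ge0$ whenever $\int|A|^2\phi\,d\sigma=0$. By Hersch's lemma, there is a conformal diffeomorphism $\Upsilon$ of $S^n$ with $\int_N|A|^2\Upsilon=0$. Its squared conformal factor is $(1-|a|^2)/(1+\ell)^2$, where $\ell=a\cdot x$ and $|a|<1$. We extend its components homogeneously of degree zero and insert them into $Q_0$. Using $|a|^2\ge\ell^2+|\nabla\ell|^2$ and $\Delta_N\ell=-k\ell$, we get
\begin{align*}
\int_N(|A|^2-k)&\le k\int_N\Big(\frac{1-|a|^2}{(1+\ell)^2}-1\Big)\\
&\le-k\int_N\Big(\frac{|\nabla\ell|^2}{(1+\ell)^2}+\frac{2\ell}{1+\ell}\Big)=(2-k)\int_N\frac{|\nabla\ell|^2}{(1+\ell)^2}\le0.
\end{align*}
On the other hand, Simons' identity on $N$ and \eqref{kato} give
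\[
\Delta_N\log|A|\ge k-|A|^2+\tfrac14|\nabla^NA|^2/|A|^2.
\]
We may integrate this over $N$, since $|\nabla\log|A||\le\delta|A|$ is square integrable. It follows that $\nabla^NA=0$. By \cite{La}, the connected set $\reg N$ is an open part of a Clifford hypersurface. By the constancy theorem $N$ is the whole of it, and so $\Sigma=C_{p,q}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{sphere}]
The cone over the hypersurface is a shrinker whose entropy is the volume ratio. So it is a quadric. The singular points of $C_{p,q}\times\R^j$ do not have unions of hyperplanes as tangent cones. Hence the cone is a hyperplane or some $C_{p,q}$.
\end{proof}

\section{Uniqueness of weak flows}\label{app}

\begin{proof}[Proof of Theorem \ref{unique}]
In this proof, constants may depend on $M$. Let $d$ be a signed distance function of $M$. Choose $\eta>0$ so small that $d$ is smooth on $\{|d|\le2\eta\}$, and that its level sets there have entropy uniformly less than $\sqrt2+\eps_0$. Let $U_0$ be smooth and constant near infinity, with $U_0=d$ on $\{|d|\le\eta\}$ and $|U_0|>\eta$ elsewhere.

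For large $K$, the graph of $KU_0$ in $\R^{n+2}$ evolves smoothly by mean curvature flow, as the graph of a function $KU^K$. As $K\to\infty$, the functions $U^K$ converge locally uniformly to the level set solution $U$, see \cite{ES}. Write $y=x_{n+2}$. Fix a time $t_1$ by which $\{|U|\le\eta\}$ has vanished, and consider the compact part of the graphical flow where $|y|\le K\eta/2$ and $t\le t_1$.

By the coarea formula and monotonicity, as $K\to\infty$ all blowup limits with centers in this region have entropy at most $\sqrt2+\eps_0$. We claim that in this region
\begin{equation}\label{approx}
|\nabla A|\le2\delta|A|^2+C,
\end{equation}
with $C$ independent of $K$. Otherwise there is a sequence of points violating \eqref{approx} whose regularity scales tend to zero. These points stay away from $t=0$ by pseudolocality. Blowing up at the regularity scale produces a non-flat ancient boundary flow, with smooth convergence at the base point. This contradicts Theorem \ref{grad} (gradient estimate).

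By \eqref{approx} we have $(\partial_t-\Delta)|A|^2\ge\frac32|A|^4-C$. Hence, for a large $C_1$, the function
\[
w=e^{C_1t}(1+|A|^2)\Big(\frac1K+\frac{\cosh y}{\cosh(K\eta/2)}\Big)
\]
satisfies $(\partial_t-\Delta)w\ge|A|^2w$. The last component $\nu_y>0$ of the normal solves the corresponding equation, and $\nu_y\le w$ on the parabolic boundary of the region. By the maximum principle,
\begin{equation}\label{nuy}
\nu_y\le\frac CK(1+|A|^2)\qquad\text{for }|y|\le K\eta/4.
\end{equation}

Next, by \cite[Sec.~4.1]{CHHW}, a self-similar flow of hypersurfaces in $\R^{n+2}$ with entropy less than $3/2$ is a plane if its spine has parabolic dimension at least $n$. By quantitative stratification \cite{CHN}, the points of regularity scale less than $r$ in a slab $|y-y_0|\le1$ can therefore be covered by $Cr^{-n+1/2}$ parabolic balls of radius $r$. Each of these balls carries space-time area at most $Cr^{n+3}$. Thus $\iint|A|^2\le C$ on each such slab.

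Since $\nu_y$ is the Jacobian of the projection to $\R^{n+1}$, summing \eqref{nuy} over slabs gives
\[
\big|\{(x,t):|U^K|\le2h,\ t\le t_1\}\big|=\iint_{|y|\le2Kh}\nu_y\le Ch
\]
for $h\le\eta/8$ and large $K$. Letting $K\to\infty$, we see that $\{|U|\le h\}$ has volume at most $Ch$. This set is the level set flow of the $h$-neighborhood of $M$. In particular $\{U=0\}$ has measure zero. By comparison with shrinking balls, none of its time slices has interior points.
\end{proof}

\end{document}
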